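# Random hypersurfaces of fixed degree over a finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbb F_q$ and a degree $d\ge3$. We prove that the probability that a random hypersurface of degree $d$ in $\mathbb P^n$ is smooth tends to $\prod_{i\ge1}(1-q^{-i})$ as $n\to\infty$. The convergence is exponential and uniform in $q$ and $d$. The same method gives a power-saving error term, uniform in the characteristic, in Poonen's Bertini theorem. It also proves Conjecture 5.2 of Poonen's paper, so that his arithmetic Bertini theorem follows from the $abc$ conjecture alone.

## 1. Introduction

Let $f$ be a uniformly random form of degree $d$ in $n+1$ variables over $\mathbb F_q$, and let $H_f\subset\mathbb P^n$ be its zero scheme. Write $\pi_q(n,d)$ for the probability that $H_f$ is a smooth hypersurface.

### Previous results

Let $X\subset\mathbb P^n$ be smooth and quasiprojective of dimension $m$. Poonen [P] proved that the probability that $H_f\cap X$ is smooth of dimension $m-1$ tends to $\zeta_X(m+1)^{-1}$ as $d\to\infty$. In particular, for fixed $n$,
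$$\lim_{d\to\infty}\pi_q(n,d)=\prod_{i=1}^{n+1}(1-q^{-i}).$$
The best general error term I know is that of Bucur and Kedlaya [BK, Theorem 1.2], which follows work of Bucur, David, Feigon and Lalín [BDFL] on plane curves. In characteristic $p$ it is
$$O\big(d^{-1/m}+d^mq^{-d/\max(m+1,p)}\big).\tag{1}$$
Poonen's sieve has been adapted to many other problems in large degree; see for instance [EW], [W], [OS].

The bound (1) gives nothing when $d$ is fixed and $n$ grows. In that regime $f$ has only polynomially many coefficients, whereas Bézout's bound for the degree of an isolated singular point is exponential in $n$. Moreover, Poonen controls points of large degree by adding random $p$-th powers to $f$, and this is impossible when $d<p$. I know of no previous proof, for any $q$ and any $d\ge3$, that $\pi_q(n,d)$ converges or even stays bounded away from $0$ as $n\to\infty$.

### New results

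**Theorem 1.** There is an absolute constant $n_0$ such that for every prime power $q$, every $d\ge3$ and every $n\ge n_0$,
$$\Big|\pi_q(n,d)-\prod_{i=1}^{n+1}(1-q^{-i})\Big|\le 17\,q^{-n/4}.$$

Thus a cubic form in many variables is asymptotically as likely to be nonsingular as a square matrix is to be invertible. Over $\mathbb F_2$ the limit is $0.2887\ldots$. The hypothesis $d\ge3$ is necessary: for quadrics and odd $q$ the limit is the classical product $\prod_{i\ge1}(1-q^{1-2i})$.

The second theorem replaces (1) by a power saving. Throughout, *jet* means first-order jet.

**Theorem 2.** Let $X\subset\mathbb P^n_{\mathbb F_q}$ be smooth of pure dimension $m\ge1$, and open in a closed subscheme defined by forms of degree at most $\delta$, where $\delta\ge1$. Let $d\ge2$ and $J=\lceil d/2\rceil$. Let $Y$ be a possibly empty set of closed points of $X$, of total degree $l<J$. Condition $f|_X$ to have a prescribed jet at each point of $Y$. Then
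$$\Big|\Pr\big(H_f\cap(X\setminus Y)\text{ is smooth of dimension }m-1\big)-\zeta_{X\setminus Y}(m+1)^{-1}\Big|\le d^{C}q^{\,l-J},$$
where $C$ depends only on $n$ and $\delta$.

Together, the theorems show that $\pi_q(n,d)-\zeta_{\mathbb P^n}(n+1)^{-1}\to0$, uniformly in $q$, whenever $n+d\to\infty$ with $d\ge3$.

**Corollary 3.** Let $X\subset\mathbb P^n_{\mathbb Z}$ be integral, quasiprojective and smooth over $\mathbb Z$, and let $k\ge1$. For all $d\ge d_0(X,k)$ and all primes $p$, a random form of degree $d$ over $\mathbb F_p$ satisfies
$$\Pr\big(\dim (H_f\cap X_{\mathbb F_p})_{\rm sing}\ge1\big)<p^{-k}.$$

The case $k=2$ proves [P, Conjecture 5.2], which asks for a bound $c/p^2$ for all large $d$ and $p$. Poonen proved that bound when the closure of $X_{\mathbb Q}$ has at most isolated singularities. His Bertini theorem for arithmetic schemes [P, Theorem 5.1] assumes this conjecture and $abc$, so it now needs only $abc$.

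**Corollary 4.** Fix $n,m,\delta$, and let $q,d\to\infty$ in any manner. Let $X$ be as in Theorem 2, put $\nu=\#X(\mathbb F_q)$, and assume $\nu/q\to\infty$. Put $\theta=(q^m-1)/(q^{m+1}-1)$. Conditionally on $H_f\cap X$ being smooth of dimension $m-1$,
$$\frac{\#(H_f\cap X)(\mathbb F_q)-\nu\theta}{\sqrt{\nu\theta(1-\theta)}}$$
converges to a standard Gaussian, in distribution and in all moments.

This was known for $d>q^{1+\varepsilon}$ and for bounded characteristic [BDFL], [BK, §3]. Bucur and Kedlaya suggested that the restriction was an artifact of their error term.

### Method

We follow the argument of Kurlberg and Rudnick [KR] for squarefree polynomials. Evaluation maps are surjective, so local conditions of small total degree are exactly independent. A truncated Möbius sum then produces the Euler product. In their setting the tail is harmless, because a polynomial of degree $d$ has no repeated factor of degree greater than $d/2$.

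We supply a tail estimate in all dimensions. A form over $\mathbb F_q$ that is singular at $P$ is also singular at the Frobenius conjugates $FP,\dots,F^{J-1}P$. When these conditions are independent, they save a factor $q^{(n+1)J}$. They have degree about $q^J$ in the $n$ coordinates of $P$, so letting $P$ vary costs only about $q^{nJ}$. This use of Frobenius with Bézout's theorem is in the spirit of Stöhr and Voloch [SV].

For fixed $d$ there is an additional loss, at least exponential in $n$. Sections 4 and 5 overcome it.

## 2. Two lemmas

Let $K=\overline{\mathbb F}_q$, and let $F$ raise coordinates to the $q$-th power. The rank of a Galois-stable system of linear conditions may be computed over $K$.

For a finite set $Z$ of closed points, $\deg Z$ is its number of geometric points and $\mu(Z)=(-1)^{|Z|}$. Then
$$\zeta_X(m+1)^{-1}=\sum_{Z\subset X}\mu(Z)q^{-(m+1)\deg Z}.$$

Since $\prod_{i\ge1}(1-q^{-i})>1/4$, the number $\binom{a+b}{a}_q$ of $a$-dimensional subspaces of $\mathbb F_q^{a+b}$ is at most $4q^{ab}$. There are $\binom{n+k}{k}_q$ effective zero-cycles of degree $k$ on $\mathbb P^n$, so
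$$\#\{Z\subset\mathbb P^n:\deg Z=k\}\le4q^{nk}.\tag{2}$$

The degree of an affine variety means the degree of its projective closure. We use two standard facts about an irreducible closed subvariety $W$ of affine space over $K$; see [H].

**(A)** The closure of the image of $W$ under a linear map has degree at most $\deg W$.

**(B)** If $W_i$ are the components of a subset of $W$ cut out by polynomials of degree at most $D$, then
$$\sum_i\deg W_i\cdot D^{\dim W_i}\le\deg W\cdot D^{\dim W}.$$

Fact (B) follows by applying Bézout's theorem to one equation at a time. Applied to the equations $x_i^q=x_i$, it shows that $W$ has at most $\deg W\cdot q^{\dim W}$ points with coordinates in $\mathbb F_q$. Here $W$ need not be defined over $\mathbb F_q$.

**Lemma 5.** Let $W\subset\mathbb A^n_K$ be irreducible and closed, of dimension $w$. Consider a system of affine-linear equations in $t\in K^N$ whose coefficients are polynomials of degree at most $\Delta$ in $P\in\mathbb A^n_K$, where $\Delta\ge1$. Let $\operatorname{rk}(P)$ be the rank of its linear part.

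The proportion of $t\in\mathbb F_q^N$ that solve the system for some $P\in W$ with $\operatorname{rk}(P)\ge r$ is at most
$$\deg W\cdot\big((N+1)\Delta q\big)^w q^{-r}.$$

*Proof.* Embed $W\times\mathbb A^N$ in affine space using the nonconstant monomials $P^\alpha$ and $P^\alpha t_i$ with $|\alpha|\le\Delta$. This is an affine chart of the embedding of $\overline W\times\mathbb P^N$ by $\mathcal O(\Delta,1)$. Its image therefore has degree
$$E=\binom{N+w}{w}\Delta^w\deg W\le((N+1)\Delta)^w\deg W.$$
The set of solutions $(P,t)$ is a linear section of this image. By (B), the degrees of its components sum to at most $E$.

Suppose that a component contains a point with $\operatorname{rk}(P)\ge r$. Such points then form a dense open subset of it, whose fibres over $W$ have dimension at most $N-r$. So the component has dimension at most $N+w-r$.

Projection to $t$ is linear in our coordinates. By (A), the vectors being counted lie on varieties of dimension at most $N+w-r$ and total degree at most $E$. There are at most $Eq^{N+w-r}$ of them. ∎

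**Lemma 6.** Let $\mathcal D$ be a nonempty finite family of finite sets, closed under taking subsets. For a set $\Sigma$ put
$$M(\Sigma)=\sum_{Z\in\mathcal D,\ Z\subset\Sigma}(-1)^{|Z|}.$$
Then $M(\emptyset)=1$, and for every $P\in\Sigma$,
$$|M(\Sigma)|\le\#\{Z\in\mathcal D: Z\subset\Sigma\setminus\{P\},\ Z\cup\{P\}\notin\mathcal D\}.$$

*Proof.* All other terms cancel in pairs $Z$, $Z\cup\{P\}$. ∎

## 3. Large degree

**Proof of Theorem 2.** Call a point of $X$ *bad* if the jet of $f|_X$ vanishes there.

Over $K$, the jets at any $J$ or fewer distinct points can be prescribed independently. Indeed, single out one point. For each other point choose a linear form that vanishes there but not at the chosen point. The product of their squares has degree at most $d-1$. Its multiples of degree $d$ realize every jet at the chosen point and have zero jet at the others.

Put $J'=J-l$. Let $\Sigma$ be the set of bad closed points of $X\setminus Y$, and let $\mathcal D$ consist of the sets $Z\subset X\setminus Y$ with $\deg Z<J'$. By independence,
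$$\mathbb E\,M(\Sigma)=\sum_{Z\in\mathcal D}\mu(Z)q^{-(m+1)\deg Z}.$$

Fix $Z\in\mathcal D$ of degree $k$. Let $E_Z$ be the event that $Z\subset\Sigma$ and that $\Sigma\setminus Z$ contains a point of degree at least $J'-k$. We claim that
$$\Pr(E_Z)\le\Lambda q^{-mk-J'},\qquad \Lambda=(n+1)\delta^n\big((N+1)(d+n\delta)\big)^m,\tag{3}$$
where $N=\binom{n+d}{n}$.

Work in one of the $n+1$ standard charts. By (B), the components of the closure of $X$ in this chart have total degree at most $\delta^n$.

A point $P\in X(K)$ is bad exactly when $f(P)=0$ and $df\wedge dg_1\wedge\dots\wedge dg_{n-m}$ vanishes at $P$ for all choices of $g_i$ among the defining equations. These conditions are linear in $f$. Their coefficients are polynomials in $P$ over $\mathbb F_q$ of degree at most $d+n\delta$.

Apply Lemma 5 to the system which says that $f$

- has the prescribed jets on $Y$;
- is bad on $Z$;
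- is bad at $P,FP,\dots,F^{J'-k-1}P$.

We may take $\Delta=(d+n\delta)q^{J'-k-1}$. If $P$ witnesses $E_Z$, the system holds and involves $J$ distinct geometric points, so its rank is $(m+1)J$. Summing over components and charts bounds the unconditional probability by $\Lambda q^{m(J'-k)-(m+1)J}$. Dividing by $q^{-(m+1)l}$, the probability of the prescribed jets, proves (3).

We have $\#X(\mathbb F_{q^i})\le Dq^{mi}$ with $D=(n+1)\delta^n$. So the zeta function of $X$ is dominated coefficientwise by $(1-q^mT)^{-D}$. Hence there are at most $b_kq^{mk}$ sets $Z$ of degree $k$, with $b_k=(k+1)^D$. By Lemma 6 and (3), the error in the theorem is at most
$$\Lambda q^{-J'}\sum_{k<J'}b_k+\sum_{k\ge J'}b_kq^{-k}.\tag{4}$$
This is at most $d^Cq^{-J'}$. ∎

For $X=\mathbb P^n$ and $Y=\emptyset$ we may take $\delta=1$ and $b_k=4$. If $d>n^3$, then (4) is at most $d^{O(n^2)}q^{-d/2}$, and this is at most $q^{-d/4}$ once $n$ exceeds an absolute constant. **So Theorem 1 holds for $d>n^3$.**

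**Proof of Corollary 3.** Relative dimension $0$ is trivial. Otherwise, all nonempty fibres satisfy the hypotheses of Theorem 2 with the same $n$ and $\delta$. A singular locus of positive dimension has closed points of arbitrarily large degree. By (3) with $Y=Z=\emptyset$, it occurs with probability at most $d^Cp^{-d/2}$. This is less than $p^{-k}$ for all $p$ once $d$ is large. ∎

**Proof of Corollary 4.** Fix $k$, and let $Y$ be a set of $l\le k$ rational points. At each of them, $q^m-1$ of the $q^{m+1}-1$ nonzero jets have value zero. Also $\zeta_X(m+1)\le2^D$. By Theorem 2, the probability that $Y\subset H_f$, given smoothness, is therefore $\theta^l+O(d^Cq^{l-J})$.

Expand the $k$-th moment of $\#(H_f\cap X)(\mathbb F_q)-\nu\theta$ in terms of these probabilities. It differs from the $k$-th central moment of the binomial law with parameters $\nu,\theta$ by $O((2\nu)^kd^Cq^{k-J})$. Since $\nu\le Dq^m$, this tends to $0$ as $d\to\infty$, uniformly in $q$. The binomial variance tends to infinity, so the normalized binomial moments tend to the Gaussian moments. ∎

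## 4. Cubics and Frobenius orbits

Let $P=(x_1,\dots,x_n)\in\mathbb A^n(K)$. Let $r_j(P)$ be the rank of the map
$$K[X_1,\dots,X_n]_{\le3}\longrightarrow K^{(n+1)j}$$
that takes jets at $P,FP,\dots,F^{j-1}P$. Call $P$ *$j$-good* if this map is surjective. Every point is $1$-good, and a $(j+1)$-good point is $j$-good.

For $I\subset[n]=\{1,\dots,n\}$, write $P_I=(x_i)_{i\in I}$. Let $A_I\subset K$ be the $\mathbb F_q$-span of the monomials of degree at most $2$ in these coordinates, and put $h_I=\dim_{\mathbb F_q}A_I$.

Moore's determinant $\det(a_k^{q^i})_{0\le i,k<h}$ is nonzero when $a_0,\dots,a_{h-1}$ are linearly independent over $\mathbb F_q$ [M]. It follows that:

**(M)** If $A\subset K$ has $\mathbb F_q$-dimension $h$, the vectors $(a,a^q,\dots,a^{q^{j-1}})$ with $a\in A$ span a $K$-space of dimension $\min(j,h)$.

In particular, polynomials in $K[X_I]_{\le2}$ take arbitrary values at $P,\dots,F^{j-1}P$ if and only if $j\le h_I$.

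**Lemma 7.** Suppose that $I\ne\emptyset$ and $P_I$ is $j$-good. Then $h_I\ge j$. If moreover $I\subset I'$ and $j\le J\le h_{I'}$, then
$$r_J(P)\ge(|I'|+1)j+(n-|I'|)J.$$

*Proof.* A partial derivative of a cubic in $X_I$ is quadratic, and by hypothesis it takes arbitrary values at the first $j$ conjugates. So $h_I\ge j$.

Consider three groups of functionals, each paired with a space of cubics.

1. The value and the $\partial_a$ with $a\in I$, at the first $j$ conjugates. Use the cubics in $X_I$.
2. The $\partial_a$ with $a\in I'\setminus I$, at the first $j$ conjugates. Use the span of the $X_aQ(X_I)$ with $\deg Q\le2$.
3. The $\partial_a$ with $a\notin I'$, at the first $J$ conjugates. Use the span of the $X_aQ(X_{I'})$ with $\deg Q\le2$.

Each space realizes all values of its own group of functionals, by the hypothesis or by (M). It is annihilated by the later groups. So all the listed functionals are independent. ∎

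We need good points for which the number of conjugates is much larger than the dimension.

**Lemma 8.** Let $L\ge1$, $R=\lceil(15L)^{1/3}\rceil$ and $v=4R^2+6R+13$. Then $\mathbb A^v(K)$ contains an $L$-good point.

*Proof.* Put $M_a=R^2+aR+a^2$ for $a=0,1,2,3$, so that $\sum_a M_a=v+1$. These integers have the following property.

$(*)$ If $a,b,c$ are distinct and $k_aM_a+k_bM_b+k_cM_c=0$, with integer coefficients and each term less than $L$ in absolute value, then $k_a=k_b=k_c=0$.

Indeed, $|k_i|<R/15$, so $|\sum i^2k_i|<R$ and $|\sum ik_i|<R$. Reducing modulo $R$ twice gives $\sum i^2k_i=\sum ik_i=\sum k_i=0$. The Vandermonde determinant then gives $(*)$.

Use homogeneous coordinates $Y_{a,z}$ on $\mathbb P^v$, where $0\le a\le3$ and $z\in\mathbb Z/M_a$. Define a vector $p_i$ by $Y_{a,z}(p_i)=1$ if $z\equiv i\pmod{M_a}$, and $0$ otherwise. Then $p_{i+1}=\sigma p_i$ for a permutation matrix $\sigma$.

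We show that the cubic forms singular at $p_1,\dots,p_{L-1}$ realize every jet at $p_0$. For distinct $a,b,c$, the monomial $Y_{a,z}Y_{b,0}Y_{c,0}$ is singular at $p_i$ unless at least two of the congruences
$$i\equiv z\pmod{M_a},\qquad i\equiv0\pmod{M_b},\qquad i\equiv0\pmod{M_c}$$
hold. By $(*)$, the last two never hold together for $0<i<L$.

Given $(a,z)$, call $b\ne a$ *forbidden* if the first two congruences have a common solution $0<i<L$. Suppose that $b\ne c$ were both forbidden, with solutions $i$ and $i'$. Then $M_b\mid i$, $M_c\mid i'$ and $M_a\mid i-i'$, contradicting $(*)$. So at most one index is forbidden, and we can choose $b,c$ to make the monomial singular at $p_1,\dots,p_{L-1}$.

In the chart $Y_{0,0}=1$, local coordinates at $p_0$ are the $Y_{a,z}$ with $z\ne0$, together with $y_a=Y_{a,0}-1$ for $a=1,2,3$. For $z\ne0$, our monomial has jet $Y_{a,z}$. For $z=0$ no index is forbidden, and we obtain the jets
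$$1+y_1+y_2,\quad 1+y_1+y_3,\quad 1+y_2+y_3,\quad 1+y_1+y_2+y_3.$$
In every characteristic, all these jets together span the jet space at $p_0$.

Applying $\sigma^i$, the cubics singular at $p_{i+1},\dots,p_{i+L-1}$ realize every jet at $p_i$. We can therefore prescribe the jets at $p_{L-1},p_{L-2},\dots,p_0$ in turn.

By Lang's theorem [L], there is $g\in\mathrm{GL}_{v+1}(K)$ with $g^{-1}F(g)=\sigma$. Then $F^i(gp_0)=gp_i$. Independence of jets is invariant under $g$. So $[gp_0]$ is $L$-good in any standard chart containing it. ∎

## 5. Singular points are almost always free

Call a closed point of $\mathbb P^n$, or a finite set of closed points, *free* if its geometric points are linearly independent. A free set has degree at most $n+1$.

**Proposition 9.** Let $n$ exceed a suitable absolute constant, and let $3\le d\le n^3$. The probability that $H_f$ is singular at a closed point which is not free is at most $q^{-n+n^{3/4}}$.

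*Proof.* At the cost of a factor $n+1$, we work in one standard chart $\mathbb A^n$.

Condition on the terms of the dehomogenized $f$ of degree greater than $3$. There remain $N=\binom{n+3}{3}\le n^3-1$ uniformly random coefficients. If $f$ is singular at $P$, it is singular at $P,FP,\dots,F^{J-1}P$. Apply Lemma 5 to these equations with $\Delta=dq^{J-1}$. For every irreducible closed $W\subset\mathbb A^n_K$ and every $J\ge1$, we get
$$\Pr\big(f\text{ is singular at some }P\in W\text{ with }r_J(P)\ge r\big)\le\deg W\,(n^6q^J)^{\dim W}q^{-r}.\tag{5}$$

Put $s=\lceil8\log_2n\rceil$ and $L=ns$. Take $v$ from Lemma 8 and put $u=v+2s$. Then $u=O((n\log n)^{2/3})$.

Given $P$, let $j=j(P)$ be the largest integer at most $L$ such that $P_I$ is $j$-good for some $I$ of size $v$. Fix such an $I$, and put $h=h_{[n]}$. By Lemma 7, $h\ge h_I\ge j$.

If $A_{I'}\ne A_{[n]}$, we can increase $h_{I'}$ by adding at most two indices to $I'$. Start from $I$, do this at most $s$ times, and then add arbitrary indices. We obtain a set $I'\supset I$ with
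$$|I'|=u,\qquad h_{I'}\ge\min(j+s,h).\tag{6}$$
We divide the non-free singular points into three types.

**Type 1: $j=L$.** By Lemma 7, $r_L(P)=(n+1)L$. Apply (5) with $W=\mathbb A^n$. A singular point of this type exists with probability at most $n^{6n}q^{-ns}\le q^{-n}$.

**Type 2: $j<L$ and $h\ge j+s$.** Fix $j$. The point $P$ lies in the closed set
$$B_j=\{P:\text{no projection }P_I\text{ with }|I|=v\text{ is }(j+1)\text{-good}\}.$$
This set is cut out by minors of degree at most
$$3(v+1)(1+q+\dots+q^j)\le nq^j.$$

Every component $W$ of $B_j$ has dimension less than $v$. Otherwise $W$ would dominate $\mathbb A^I$ for some $I$ of size $v$. But by Lemma 8, the $(j+1)$-good points form a nonempty open subset of $\mathbb A^I$.

By (B), $\sum_W\deg W\,(nq^j)^{\dim W}\le(nq^j)^n$. Therefore
$$\sum_W\deg W\,(n^6q^{j+s})^{\dim W}\le(nq^j)^n(n^5q^s)^v.$$
By (6) and Lemma 7, $r_{j+s}(P)\ge(n+1)j+(n-u)s$. So (5) bounds the probability, for this $j$, by
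$$n^{n+5v}q^{-(n-u-v)s}\le n^{2n}q^{-ns/2}\le q^{-n}.$$
Summing over $j$, this type contributes at most $Lq^{-n}$.

**Type 3: $j<L$ and $h<j+s$.** Now (6) and Lemma 7 give
$$A_{I'}=A_{[n]},\qquad \dim A_{[n]}=h,\qquad r_h(P)\ge(n+1)h-(u+1)s.\tag{7}$$

Let $V\subset A_{[n]}$ be the $\mathbb F_q$-span of $1,x_1,\dots,x_n$. If $V=A_{[n]}$, then $V$ is closed under multiplication, so it is the residue field of $P$. In that case $\dim V=\deg P$, and (M) shows that $P$ is free. Since $P$ is not free, $V$ is a proper subspace of $A_{[n]}$.

Fix $h$ and $I'$. Let $\mathcal B$ be the set of forms singular at a non-free point satisfying (7). Choose one such point $P_f$ for each $f\in\mathcal B$.

Take independent uniformly random $Q_1,\dots,Q_h\in\mathbb F_q[X_{I'}]_{\le2}$. For each $f$, their values at $P_f$ form a basis of the corresponding space $A_{[n]}$ with probability greater than $1/4$. By averaging, we can fix $Q_1,\dots,Q_h$ that work for at least a quarter of $\mathcal B$.

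For such an $f$, the point $P_f$ lies on a graph
$$W_c=\Big\{X_a=\sum_{i=1}^hc_{a,i}Q_i(X_{I'})\ \text{ for all }a\notin I'\Big\},\qquad c_a\in\mathbb F_q^h.$$
Because $V\ne A_{[n]}$, the vectors $c_a$ lie in a common hyperplane of $\mathbb F_q^h$. So there are at most $q^hq^{(h-1)(n-u)}$ graphs to consider.

Each graph is irreducible of dimension $u$. It is an affine-linear image of the quadratic Veronese embedding of $\mathbb A^u$, so its degree is at most $2^u$. By (5) and (7),
$$\begin{aligned}\Pr(\mathcal B)&\le4\,q^{h+(h-1)(n-u)}\,2^u(n^6q^h)^u\,q^{-(n+1)h+(u+1)s}\\&=4(2n^6)^u\,q^{-n+u+(u+1)s}.\end{aligned}$$
There are at most $(L+s)n^u$ choices of $(h,I')$.

Adding the three types over all charts gives $q^{-n+O(u\log n)}$, with an absolute implied constant. Since $u\log n=o(n^{3/4})$, the proposition follows. ∎

## 6. Proof of Theorem 1

It remains to sieve over free points. In this section, the dimension of a span means its dimension as a subspace of $K^{n+1}$. The span of a set of closed points is defined over $\mathbb F_q$. Let $h(Z)$ be the number of independent conditions that vanishing on $Z$ imposes on quadratic forms.

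**Lemma 10.** Let $d\ge3$, and suppose that $Z$ spans a space of dimension $\kappa$. Then
$$\Pr(f\text{ is singular on }Z)\le q^{-\kappa^2-(n+1-\kappa)h(Z)}.$$
If $Z$ is free, this probability equals $q^{-(n+1)\deg Z}$.

*Proof.* Over $K$, choose coordinates so that $\kappa$ of the points of $Z$ are the first $\kappa$ coordinate points.

The $\kappa^2$ forms $X_i^{d-1}X_{i'}$ with $0\le i,i'<\kappa$ have independent jets at these points, because $d\ge3$. Their derivatives $\partial_a$ vanish for $a\ge\kappa$.

For each $a\ge\kappa$, consider the forms $X_aG(X_0,\dots,X_{\kappa-1})$ with $\deg G=d-1\ge2$. They show that the values of $\partial_a$ on $Z$ contribute at least $h(Z)$ further independent conditions. This proves the inequality.

If $Z$ is free, then $\kappa=h(Z)=\deg Z$, and the lower bound for the rank equals the total number of conditions. ∎

**Lemma 11.** Let $Z$ be free of degree $k$, and let $P\notin Z$ be a free closed point of degree $e$. Then $h(Z\cup\{P\})\ge k+e/2$. If $P$ is not contained in the span of $Z$, then $h(Z\cup\{P\})=k+e$.

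*Proof.* Represent evaluation of quadratic forms at a vector $x$ by the matrix $xx^{T}$. Let $U$ be the matrix whose columns represent the geometric points $P_1,\dots,P_e$ of $P$. Let $\mathcal C$ be the space of $c\in K^e$ for which $U\operatorname{diag}(c)U^T$ is a linear combination of the matrices $zz^T$ with $z\in Z(K)$. Then
$$h(Z\cup\{P\})=k+e-\dim\mathcal C.$$

Since $U$ is injective, the column space of $U\operatorname{diag}(c)U^T$ is spanned by the $P_i$ with $c_i\ne0$. So if $\mathcal C\ne0$, some $P_i$ lies in the span of $Z$, and by conjugation they all do. This proves the second assertion.

Suppose that $\mathcal C\neq0$. Work in the span of $Z$, with the points of $Z$ as coordinate points. Then $c\in\mathcal C$ exactly when $U\operatorname{diag}(c)U^T$ is diagonal.

Choose $c\in\mathcal C$ whose support contains the support of every element of $\mathcal C$, and discard the $P_i$ with $c_i=0$. The remaining $P_i$ span the column space of a diagonal matrix, which is a coordinate subspace. After restricting to it, we may assume that $U$ is invertible.

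For $c'\in\mathcal C$, the matrix $U\operatorname{diag}(c_i'/c_i)U^{-1}$ is a quotient of diagonal matrices, so it is diagonal. If a ratio $c_i'/c_i$ occurred only once, then $P_i$ would span an eigenspace of this matrix. It would then be a coordinate point, contrary to $P\notin Z$. So the ratios take at most $e/2$ distinct values.

Thus $\mathcal C$ lies in a finite union of subspaces of dimension at most $e/2$. Hence $\dim\mathcal C\le e/2$. ∎

**Proof of Theorem 1.** By Section 3 we may assume $3\le d\le n^3$. Put $\rho=\lfloor n/4\rfloor$. Let $\Sigma$ be the set of free closed points at which $f$ is singular. By Proposition 9,
$$|\pi_q(n,d)-\Pr(\Sigma=\emptyset)|\le q^{-n+n^{3/4}}.\tag{8}$$
Let $\mathcal D$ be the family of free sets of degree at most $\rho$.

*The main term.* By Lemma 10,
$$\mathbb E\,M(\Sigma)=\sum_{Z\in\mathcal D}\mu(Z)q^{-(n+1)\deg Z}.$$
The sum over all $Z$ equals $\prod_{i=1}^{n+1}(1-q^{-i})$. By (2), the sets of degree greater than $\rho$ contribute at most $\sum_{k>\rho}4q^{-k}\le8q^{-n/4}$ in absolute value.

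A non-free set of degree $k\le\rho$ lies in a rational subspace of dimension $k-1$. So the non-free sets of degree $k$ contribute at most
$$4q^{(k-1)(n+2-k)}\cdot4q^{(k-2)k}\cdot q^{-(n+1)k}=16q^{-n-2}.$$
Hence
$$\Big|\mathbb E\,M(\Sigma)-\prod_{i=1}^{n+1}(1-q^{-i})\Big|\le8q^{-n/4}+4nq^{-n-2}.\tag{9}$$

*The sieve error.* Enumerate the closed points in order of nondecreasing degree. Apply Lemma 6 with $P$ the first point of $\Sigma$. This gives
$$|\Pr(\Sigma=\emptyset)-\mathbb E\,M(\Sigma)|\le\sum_{(Z,P)}\Pr(f\text{ is singular on }Z\cup\{P\}).$$
Here $Z\in\mathcal D$, the point $P$ is free and precedes every point of $Z$, and $Z\cup\{P\}\notin\mathcal D$.

If $Z\cup\{P\}$ is free, it has degree greater than $\rho$, and it determines the pair $(Z,P)$. By (2) and Lemma 10, these pairs contribute at most $8q^{-n/4}$.

Otherwise $Z\ne\emptyset$. Put $k=\deg Z$ and $e=\deg P$, so that $e\le k\le\rho$. The span of $Z\cup\{P\}$ has dimension $\kappa=k+t$ with $0\le t<e$. In particular $\kappa\le n/2$.

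Choose first $Z$, then this span, and then $P$. The number of pairs with given $(k,e,t)$ is at most
$$64\,q^{\,nk+t(n+1-\kappa)+(\kappa-1)e}.$$
By Lemma 10 they contribute at most $64q^{E}$, where
$$E=nk+t(n+1-\kappa)+(\kappa-1)e-\kappa^2-(n+1-\kappa)h$$
and $h$ is the lower bound for $h(Z\cup\{P\})$ from Lemma 11.

If $t>0$, then $h=k+e$, and
$$E=-\kappa-(e-t)(n+2-2\kappa)\le\kappa-n-2\le-n/2.$$
If $t=0$, then $h=k+e/2$, and
$$E=-k-\tfrac e2(n+3-3k)\le-\tfrac12(n+3-k)\le-3n/8.$$
There are at most $n^3$ triples $(k,e,t)$. Therefore
$$|\Pr(\Sigma=\emptyset)-\mathbb E\,M(\Sigma)|\le8q^{-n/4}+64n^3q^{-3n/8}.\tag{10}$$

The bounds (8), (9) and (10) sum to at most $17q^{-n/4}$ once $n$ exceeds an absolute constant. ∎
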